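\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\rr{\mathbf{r}}
\newcommand\vv{\mathbf{v}}
\newcommand\yy{\mathbf{y}}
\newcommand\zz{\mathbf{z}}
\newcommand\ee{\mathbf{e}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\ep{\varepsilon}
\newcommand\tV{{\widetilde V}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Manin's conjecture in degree $k$ and $2k-1$ variables]
{Manin's conjecture for a family of hypersurfaces of degree $k$ in $2k-1$
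variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for all hypersurfaces
$\ell_1\cdots\ell_k=\ell_{k+1}\cdots\ell_{2k}$ in $\PP^{2k-2}$, where $k\ge4$
and the $\ell_i$ are rational linear forms, any $2k-1$ of which are independent.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

Counting rational points on a hypersurface becomes especially delicate when the
number of variables is less than twice the degree. Manin's conjecture
\cite{fmt} still makes a prediction in this range, but even square-root
cancellation on the minor arcs would not allow the circle method to confirm it.
In this paper we confirm it for the hypersurfaces
$\ell_1\cdots\ell_k=\ell_{k+1}\cdots\ell_{2k}$ in $\PP^{2k-2}$, for every
$k\ge4$ and all rational linear forms $\ell_i$ of which any $2k-1$ are
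independent. Taking the $\ell_i$ as coordinates, we obtain the variety
$V\subset\PP^{2k-1}$ given by
\begin{equation}\label{eq:V}
x_1\cdots x_k-y_1\cdots y_k=\sum_{i=1}^k(a_ix_i-b_iy_i)=0,
\end{equation}
where the $a_i,b_i$ are arbitrary non-zero integers. The first case is that of
quartic fivefolds.

For $\pi\in S_k$ let $V_\pi$ be the linear space on which
$a_ix_i=b_{\pi(i)}y_{\pi(i)}$ for all $i$. These spaces lie in $V$ precisely
when $a_1\cdots a_k=b_1\cdots b_k$, and we then say that $V$ is of \emph{Segre
type}. Let $U\subset V$ be the complement of the $V_\pi$ and the coordinate
hyperplanes. If $z\in U(\QQ)$ is represented by a primitive integer vector
$\zz=(x_1,\dots,x_k,y_1,\dots,y_k)$, its anticanonical height is
$H(z)=\max_i\{|x_i|,|y_i|\}^{k-1}$. We put
\[
N_{U,H}(B):=\#\{z\in U(\QQ)\mid H(z)\le B\}.
\]

Throughout the paper $d:=(k-1)^2$. This is the dimension of the Birkhoff
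polytope $\cD$ of doubly stochastic $k\times k$ matrices $D$, on which we
measure volume in the coordinates $D_{ij}$ with $i,j<k$. For each place $v$ of
$\QQ$, let $\mu_v$ be the Leray measure defined by the two forms in
\eqref{eq:V} on the smooth locus of the affine cone over $V$. Our main result
is as follows.

\begin{theorem}
Let $k\ge4$. As $B\to\infty$, we have
\[
N_{U,H}(B)\sim c_{V,H}B(\log B)^{(k-1)^2},
\]
where
\[
c_{V,H}=\frac{\vol(\cD)}{2(k-1)^d}\cdot\omega_\infty\cdot
\prod_p\Big(1-\frac1p\Big)^d\Big(1-\frac1{p^{k-1}}\Big)\omega_p>0,
\]
with $\omega_\infty=\mu_\infty([-1,1]^{2k})$ and $\omega_p=\mu_p(\ZZ_p^{2k})$.
\end{theorem}

We check in \S~\ref{s:peyre} that $c_{V,H}$ is the constant predicted by Peyre
\cite{peyre}. The proof also shows that the points are equidistributed. Given
a box $\cB\subset[-1,1]^{2k}$, a modulus $q\ge1$ and $\zz_0\in\ZZ^{2k}$, put
$\Omega_\infty=\cB$ and $\Omega_p=\zz_0+q\ZZ_p^{2k}$. Let $N(X;\Omega)$ count
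the integer vectors $\zz\in X\cB$ with $\zz\equiv\zz_0\pmod q$ that represent
points of $U$. We shall prove that
\begin{equation}\label{eq:main}
N(X;\Omega)=\big(\vol(\cD)c(\Omega)+o(1)\big)X^{k-1}(\log X)^d,
\end{equation}
where
\[
c(\Omega):=\mu_\infty(\Omega_\infty)\prod_p\Big(1-\frac1p\Big)^d\mu_p(\Omega_p).
\]
For example, take $k=4$ and $a_i=b_i=1$. Then \eqref{eq:main} counts pairs of
quadruples of positive integers up to $X$ that have the same sum and the same
product, and are not permutations of one another. Their number is asymptotic to
\[
\frac{11\mu_\infty([0,1]^8)}{11340}\prod_p\Big(1-\frac1p\Big)^9
\Big(1+\frac9p+\frac9{p^2}+\frac1{p^3}+\frac1{p(p+1)}\Big)X^3(\log X)^9.
\]
Here we have used \eqref{eq:omega} and the value $\vol(\cD)=352/9!$ from
\cite{cr}.

The classical member of the family is the Segre cubic, for which $k=3$ and
$a_i=b_i=1$. Vaughan and Wooley \cite{vw} found the order of magnitude of its
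counting function, and la Bret\`eche \cite{segre} proved Manin's conjecture for
it. For larger $k$ and $a_i=b_i=1$, the system \eqref{eq:V} governs the moments
of trigonometric polynomials with random multiplicative coefficients. In that
setting Benatar, Nishry and Rodgers \cite{bnr} showed that almost all solutions
in positive integers lie on the spaces $V_\pi$. We know of no published
asymptotic formula for the remaining solutions when $k\ge4$. The first equation
in \eqref{eq:V} by itself defines a toric variety. Its solutions were counted by
Harper, Nikeghbali and Radziwi\l\l\ \cite{hnr} and by Heap and Lindqvist
\cite{hl}, and the Birkhoff polytope already appears in their formulae.

By way of comparison, Birch's theorem \cite{birch} needs more than $(k-1)2^k$
variables. Among the non-toric hypersurfaces of degree $k$ in exactly $2k$
variables that have been treated are the cubic fourfolds of Blomer, Br\"udern
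and Salberger \cite{bbs} and of Browning, Munshi and Wang \cite{bmw}. Destagnol
\cite{des} has extended the first of these results to every degree.

Our proof uses $k!$ linear fibrations of $V$. Given $\sigma\in S_k$, prescribe
ratios $r_i=x_i/y_{\sigma(i)}$ with $r_1\cdots r_k=1$. The first equation in
\eqref{eq:V} then holds identically, and the second defines a lattice of rank
$k-1$. In \S~\ref{s:par} we describe $\rr$ by $k(k-1)$ integers. Together with
the $k$ coordinates of a lattice point they fill a square matrix, whose row and
column products are the $x_i$ and $y_j$. For $k=3$ this is the substitution of
\cite{vw}. A single fibration has too many lattices to be useful, so we let the
variables that are summed first depend on the sizes of all the variables, a
device found in \cite{segre} and \cite{bd}. The logarithmic sizes form a doubly
stochastic matrix, and we sum first along the diagonal of this matrix that has
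the largest \emph{product}.

The main obstacle for $k\ge4$ is that a skew lattice of rank at least $3$ can
contain far more primitive points than its determinant suggests. We do not try
to prove that our lattices are equidistributed. Instead we bound the error in
each lattice point count by the number of lattice points in a smaller box.
These are again solutions of \eqref{eq:V}, so the counting function is bounded
in terms of its own value at a smaller height. The resulting inequality gives
an upper bound of the right order, and then shows that the errors are
negligible. For this to work we must control the lattice points that fall
outside $U$, and it is here that the choice of the largest product is needed.
We have not sought an explicit error term.

\section{Peyre's constant}\label{s:peyre}

We begin with the local densities. Let $G$ be the torus $r_1\cdots r_k=1$, with
Haar measure $\mathrm{d}^\times\rr=\prod_{i<k}\mathrm{d}r_i/|r_i|_v$ on
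$G(\QQ_v)$. The substitution $x_i=r_iy_i$ gives
\begin{equation}\label{eq:fubini}
\mu_v(\Omega_v)=\int_{G(\QQ_v)}w_v(\rr)\dd^\times\rr,
\end{equation}
where
\[
w_v(\rr):=\int_{(r_1y_1,\dots,r_ky_k,\yy)\in\Omega_v}
\delta\Big(\sum_i(a_ir_i-b_i)y_i\Big)\dd\yy
\]
and $\delta$ indicates the Leray measure on the hyperplane. The function
$w_\infty$ is continuous wherever all the $a_ir_i-b_i$ are non-zero, and $w_p$
is locally constant there.

For $\rr\in G(\QQ_p)$ put $\nu=(v_p(r_i))_i$ and
$|\nu|=\sum_i\max\{\nu_i,0\}$. On rescaling the $y_i$ we find that
\begin{equation}\label{eq:fp}
w_p(\rr)=p^{-|\nu|}f_p(\rr),\qquad
0\le f_p(\rr)\le g_p(\rr):=\min_i\frac{\max\{1,|r_i|_p\}}{|a_ir_i-b_i|_p},
\end{equation}
and that $f_p=g_p\ge1$ if $p\nmid q$. Summing over $\nu\in\ZZ^k$ with
$\sum\nu_i=0$, we have
$(1-t)^{-k}\sum_\nu t^{|\nu|}=\sum_{n\ge0}\binom{n+k-1}{k-1}^2t^n$. Euler's
hypergeometric transformation therefore yields
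\begin{equation}\label{eq:toric}
\int_{G(\QQ_p)}p^{-|\nu|}\dd^\times\rr=\sum_{j=0}^{k-1}\binom{k-1}j^2p^{-j}
=1+\frac dp+O\Big(\frac1{p^2}\Big).
\end{equation}
If $a_i=b_i=1$ and $j\ge1$, then $p^j\mid g_p(\rr)$ exactly when all the $r_i$
are congruent to $1$ modulo $p^j$. In this case it follows that
\begin{equation}\label{eq:omega}
\omega_p=\sum_{j=0}^{k-1}\binom{k-1}j^2p^{-j}+\frac{p-1}{p(p^{k-2}-1)}.
\end{equation}

We turn to the geometry, which is not needed for the proof of the theorem. The
toric variety $x_1\cdots x_k=y_1\cdots y_k$ has $k^2$ boundary divisors
$x_i=y_j=0$. The maximal cones of its fan are cones over products of two
simplices, all of whose triangulations are unimodular. It therefore has a small
projective toric resolution, and we let $\tV$ be the preimage of $V$ in it. As
no $a_i$ or $b_i$ vanishes, our hyperplane is transverse to every boundary
orbit. Hence $\tV\to V$ is small and $\tV$ is smooth along the boundary. A
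singular point in the open orbit must have all the $a_ix_i$ and $b_jy_j$ equal.
Thus $\tV$ is smooth unless $V$ is of Segre type, when it has one ordinary
double point. In dimension $2k-3\ge5$ such a point is terminal and factorial,
and so has no effect on the prediction \cite{bt}. By adjunction, $-K_\tV$ is
$k-1$ times the hyperplane class.

Let $E_{ij}\subset\tV$ be the boundary divisors. Their complement maps to $G$
by $r_i=x_i/y_i$. The fibre over $(b_i/a_i)_i$, if there is one, has
codimension $k-2\ge2$. The rest is the projectivisation of a vector bundle,
with the $k$ irreducible divisors $y_i=0$ removed. So the complement has
trivial class group, and its units are constant multiples of monomials. It
follows that $\Pic(\tV)$ is generated by the $E_{ij}$, with the relations
$\sum_lE_{il}=\sum_lE_{lj}$. It is free of rank $d+1$, in agreement with the
power of $\log B$ in the theorem. The dual lattice consists of the integer
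matrices whose row and column sums are all equal.

A general line in a general fibre of $(x_i/y_{\sigma(i)})_i$ has as its class
the permutation matrix of $\sigma$. Such lines sweep out a dense subset of
$\tV$. By Birkhoff's theorem their classes generate the dual of the cone
spanned by the $E_{ij}$, which is therefore the whole effective cone. The slice
of the dual cone in anticanonical degree $1$ is $(k-1)^{-1}\cD$, and Peyre's
normalisation gives
\[
\alpha(\tV)=\frac{\vol(\cD)}{(k-1)^{d+1}}.
\]
The Galois action on the Picard group is trivial, so $\beta(\tV)=1$. Finally,
the passage from the affine cone to $V$, as in \cite[\S~5]{peyre}, shows that
the Tamagawa number is
\[
\tau_H(\tV)=\frac{k-1}2\,\omega_\infty\prod_p\Big(1-\frac1p\Big)^{d+1}
\frac{1-p^{1-k}}{1-p^{-1}}\,\omega_p.
\]
Hence $c_{V,H}=\alpha(\tV)\beta(\tV)\tau_H(\tV)$.

\section{Matrices and lattices}\label{s:prelim}

Here we collect two elementary results. The first concerns the set
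\[
\cD_0:=\Big\{D\in\cD\ \Big|\ \prod_iD_{ii}\ge\prod_iD_{i,\pi(i)}
\text{ for all $\pi\in S_k$}\Big\}.
\]
Permuting columns preserves volume, and two of the products agree only on a
null set. Thus $\vol(\cD_0)=\vol(\cD)/k!$. Part (1) of the next lemma is due to
Marcus and Minc \cite{mm}.

\begin{lemma}\label{lem:matrix}
Let $D\in\cD_0$.
\begin{enumerate}
\item We have $D_{ii}\ge\kappa:=k^{-k}$ for every $i$.
\item Every non-empty $I\subset\{1,\dots,k\}$ contains indices $i,j$ such that
$D_{il}\le D_{ll}$ and $D_{lj}\le D_{ll}$ for all $l\in I$.
\item Let $R$ be the set of indices moved by $\pi\in S_k$, let $m=\#R$, and
let $u=\sum_{i\notin R}(1-D_{ii})$. Then
\[
\sum_{i\in R}D_{i,\pi(i)}\le
\begin{cases}
m-2+u,&\text{if $m\ge4$},\\
\sum_{i\in R}D_{ii}+2u,&\text{if $m=3$}.
\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D$ as a convex combination of permutation matrices, with weights
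$\lambda_\pi$. Omitting terms of weight zero, we have
\[
\sum_\pi\lambda_\pi\sum_i\log D_{i,\pi(i)}=\sum_{i,j}D_{ij}\log D_{ij}
\ge-k\log k.
\]
Hence $\prod_iD_{ii}\ge k^{-k}$, which gives (1).

Suppose that for each $i\in I$ there were $l(i)\in I$ with
$D_{i,l(i)}>D_{l(i),l(i)}$. The map $l$ has a cycle, and this cycle would give
a larger product than the identity. So $i$ exists in (2), and we obtain $j$ by
transposing.

For (3), put $\alpha_l=D_{l,\pi(l)}$. The entries $D_{ij}$ with $j\ne\pi(i)$
have sum $m+u-\sum_{l\in R}\alpha_l$. Let $m\ge4$ and suppose that this sum is
less than $2$. For $l\in R$, those entries in row $l$ or column $\pi(l)$
account for $2-2\alpha_l$ of it. The $m-2$ entries $D_{ii}$ with
$i\in R\setminus\{l,\pi(l)\}$ therefore have sum less than $2\alpha_l$, and
geometric mean less than $\alpha_l$. Multiplying over $l\in R$ gives
$\prod_{i\in R}D_{ii}<\prod_{l\in R}\alpha_l$, which is impossible.

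If $m=3$ we may take $\pi=(1\,2\,3)$. As $D\in\cD_0$, one of the numbers
\[
D_{11}-D_{23},\quad D_{22}-D_{31},\quad D_{33}-D_{12}
\]
is non-negative. Any two of them differ by the difference between a row sum and
a column sum of the block $R\times R$, and these sums lie in $[1-u,1]$. So the
three numbers add up to at least $-2u$.
\end{proof}

The second result expresses the error terms in lattice point counting by means
of a smaller region. Its last part is a form of Ekedahl's sieve \cite{ekedahl}
that is uniform in the lattice.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a lattice of rank $k-1$ and covolume $1$, and let
$K\subset\Lambda\otimes\RR$ be a symmetric convex body. For $0<T\le1$ put
\[
\cE:=T^{2-k}\,\#(\Lambda\cap TK).
\]
Then the following hold, with implied constants depending only on $k$.
\begin{enumerate}
\item A convex set $K'\subset K$ contains $q^{1-k}\vol(K')+O(\cE)$ points of
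each coset of $q\Lambda$ in $\Lambda$.
\item A proper subspace contains $O(\cE)$ points of $\Lambda\cap K$.
\item Let $\ell,\ell':\Lambda\to\ZZ$ be independent linear forms, bounded by
$X\ge16$ in modulus on $K$. Let $h$ be the greatest common divisor of all their
values on $\Lambda$, and let $0<\ep\le1$. The number of $\vv\in\Lambda\cap K$
with $\gcd(\ell(\vv),\ell'(\vv))>hX^\ep$ is
\[
\ll\frac1\ep\Big(\cE+\vol(K)\frac{\log\log X}{\log X}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm with unit ball $K$. By reduction theory
\cite[Chapter~VIII]{cassels}, $\Lambda$ has a basis with
$\|\sum t_i\ee_i\|\asymp\sum|t_i|\,\|\ee_i\|$. Put $P_i=1/\|\ee_i\|$. Then
$\#(\Lambda\cap TK)\gg\prod_j(1+TP_j)$, whence
$\prod_{j\ne i}(1+P_j)\ll\cE$ for each $i$. Part (1) now follows from
Davenport's lemma \cite{davenport}. We also see that only $O(\cE)$ lines
$\vv+\ZZ\ee_i$ in $\Lambda$ meet $K$. A proper subspace omits some $\ee_i$,
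and then meets each of these lines at most once. This proves (2).

In (3) we may assume that $h=1$. By (2) we may also assume that
$\Lambda\cap K$ spans the space, so that $\|\ee_i\|\ll1$. For each $i$ with
$(\ell(\ee_i),\ell'(\ee_i))\ne(0,0)$, the linear form
\[
F_i(\vv):=\ell(\vv)\ell'(\ee_i)-\ell'(\vv)\ell(\ee_i)
\]
is non-zero, constant on lines in direction $\ee_i$, and $O(X^2)$ on $K$. We
discard the $O(\cE)$ points at which one of these forms vanishes.

To each prime $p$ assign an index $i$ with
$p\nmid\gcd(\ell(\ee_i),\ell'(\ee_i))$. Take a line in direction $\ee_i$ that
has $n$ points in $K$, and on which $F_i\ne0$. If $p$ is assigned to $i$, then
$p^j$ divides both $\ell$ and $\ell'$ at no more than $1+n/p^j$ of these
points, and at none unless $p^j\mid F_i$. Now
\[
\sum_{p^j\mid F_i}\Big(1+\frac n{p^j}\Big)\log p\ll\log X+n\log\log X.
\]
Summing over the lines and over $i$, and using (1), we find that the sum of
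$\log\gcd(\ell(\vv),\ell'(\vv))$ over the remaining points is
$O(\cE\log X+\vol(K)\log\log X)$. This implies (3).
\end{proof}

\section{The parametrisation}\label{s:par}

From now on $X$ is large and $L:=\log X$. Implied constants may depend on $V$,
$\Omega$ and $\ep$. We describe only the fibration $r_i=x_i/y_i$. The other
fibrations are obtained by permuting the $y_i$, along with the $b_i$ and the
corresponding coordinates of $\Omega$. This changes neither $N(X;\Omega)$ nor
$c(\Omega)$, so all our results will apply to each of the $k!$ fibrations.

For $\rr\in G(\QQ)$ write $r_i=A_i/B_i$ in lowest terms, with $B_i>0$, and put
\[
C_i:=\max\{|A_i|,B_i\},\qquad c_i:=a_iA_i-b_iB_i.
\]
The integer solutions of \eqref{eq:V} with $x_i=r_iy_i$ are given by
\begin{equation}\label{eq:par}
x_i=A_iv_i,\quad y_i=B_iv_i,\qquad
\vv\in\Lambda_\rr:=\Big\{\vv\in\ZZ^k\ \Big|\ \sum_ic_iv_i=0\Big\}.
\end{equation}
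Such a solution lies in $[-X,X]^{2k}$ exactly when $\vv$ belongs to
\[
K_\rr:=\{\vv\in\Lambda_\rr\otimes\RR\mid|v_i|\le X/C_i\}.
\]

Call $\rr$ \emph{regular} if some $c_i$ is non-zero and, when $V$ is of Segre
type, at least three are. Every point of $U(\QQ)$ lies over a regular $\rr$.
Indeed, if all the $c_i$ vanish then the point lies on $V_{\mathrm{id}}$. If
$V$ is of Segre type and $c_3=\dots=c_k=0$, say, then the pairs
$a_1x_1,a_2x_2$ and $b_1y_1,b_2y_2$ have the same sum and product, so the point
again lies on some $V_\pi$.

Next we factorise the $A_i$ and $B_j$. For each $\nu\in\ZZ^k$ with sum zero,
fix a matrix $e(\nu)$ of non-negative integers with row sums $\max\{\nu_i,0\}$
and column sums $\max\{-\nu_j,0\}$. Its diagonal vanishes. Define positive
integers $n_{ij}$, for $i\ne j$, by $v_p(n_{ij})=e_{ij}(\nu)$ with
$\nu=(v_p(r_i))_i$. Then
\begin{equation}\label{eq:n}
|A_i|=\prod_{j\ne i}n_{ij},\qquad B_j=\prod_{i\ne j}n_{ij}.
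\end{equation}
Thus $\rr$ is determined by the $n_{ij}$ and a choice of signs. A tuple
$(n_{ij})$ arises in this way if and only if, at each prime, its matrix of
valuations is one of the $e(\nu)$. This is automatic at a prime dividing at
most one entry.

Suppose that all $C_i\le X$. Write $\log_X$ for the logarithm to base $X$, and
put $\xi_i=\log_X(C_i/|A_i|)$ and $\xi_i'=\log_X(C_i/B_i)$. Then
$\xi_i\xi_i'=0$ and $\sum\xi_i=\sum\xi_i'$. It follows that
\[
D_{ii}:=1-\log_XC_i,\qquad
D_{ij}:=\log_Xn_{ij}+\frac{\xi_i\xi_j'}{\xi_1+\dots+\xi_k}\quad(i\ne j)
\]
defines a matrix $D=D(\rr)\in\cD$, where $0/0$ is read as $0$. For
$\vv\in K_\rr$ we have
\begin{equation}\label{eq:size}
|v_i|\le X^{D_{ii}},\qquad n_{ij}\le X^{D_{ij}}.
\end{equation}
Let $\cR(X)$ be the set of regular $\rr$ with all $C_i\le X$, and let
$\cR_0(X)$ be the subset on which $D(\rr)\in\cD_0$.

It remains to choose a fibration for each solution $\zz\in[-X,X]^{2k}$. When
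$\zz$ has non-zero coordinates we put
\[
\Gamma_{ij}:=1-\log_X\frac{\max\{|x_i|,|y_j|\}}{\gcd(x_i,y_j)}\in[0,1],
\]
and we call $\sigma\in S_k$ \emph{optimal} for $\zz$ if it maximises
$\prod_i\Gamma_{i,\sigma(i)}$.

\begin{lemma}\label{lem:cover}
Let $\zz\in\ZZ^{2k}\cap[-X,X]^{2k}$ represent a point of $U$, let $r_i=x_i/y_i$
and let $D=D(\rr)$. Then $\Gamma_{ii}=D_{ii}$ and $\Gamma_{ij}\ge D_{ij}$. In
particular, if the identity is optimal for $\zz$ then $\rr\in\cR_0(X)$.
\end{lemma}

\begin{proof}
The equality is clear. For $i\ne j$, the integer $n_{ij}$ divides $x_i$ and
$y_j$. Since $D$ is doubly stochastic, \eqref{eq:n} and \eqref{eq:size} show
that $|x_i|/n_{ij}$ and $|y_j|/n_{ij}$ are at most $X^{1-D_{ij}}$. This gives
the inequality, and the last assertion follows.
\end{proof}

\section{The main argument}\label{s:main}

For regular $\rr$ we define
\[
g:=\gcd(c_1,\dots,c_k),\quad \eta:=\max_i\frac{|c_i|}{C_i},\quad
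\Phi(\rr):=\frac g\eta,\quad \Delta(\rr):=\prod_i\frac{C_i}{B_i}.
\]
Note that $g=\prod_pg_p(\rr)$, that $\eta\ll1$, and that
$\Delta(\rr)^{-1}\le|r_i|\le\Delta(\rr)$. The measure for which $\Lambda_\rr$
has covolume $1$ is $g\,\delta(\sum c_iv_i)\dd\vv$. Writing
$w(\rr):=\prod_vw_v(\rr)$, we therefore have
\begin{equation}\label{eq:vol}
w(\rr)X^{k-1}\le\vol(K_\rr)\ll\frac{\Phi(\rr)X^{k-1}}{C_1\cdots C_k}.
\end{equation}
By Lemma~\ref{lem:lattice}(1), the number of $\vv\in\Lambda_\rr$ for which
\eqref{eq:par} gives a vector $\zz\in X\cB$ with $\zz\equiv\zz_0\pmod q$ is
\begin{equation}\label{eq:fibre}
w(\rr)X^{k-1}+O\big(\cE_\rr(T)\big),\qquad
\cE_\rr(T):=T^{2-k}\,\#(\Lambda_\rr\cap TK_\rr).
\end{equation}
Here $T\in(0,1]$ is at our disposal. No implied constant will depend on $T$,
but we always assume that $X$ is sufficiently large in terms of $T$.

Our task is to sum \eqref{eq:fibre} over $\cR_0(X)$. We bound the volumes in
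\S~\ref{s:vol}, and the error terms in \S~\ref{s:first} and \S~\ref{s:second}.
The main term is evaluated in \S~\ref{s:sum}, and the $k!$ fibrations are put
together in \S~\ref{s:final}.

\subsection{Volumes}\label{s:vol}

The factor $\Phi(\rr)$ measures how close $\rr$ is to $(b_i/a_i)_i$, at all
places together. We need to know that its large values are rare.

\begin{lemma}\label{lem:vol}
For $Q\ge1$ we have
\[
\sum_{\rr\in\cR(X)}\frac{\Phi(\rr)}{C_1\cdots C_k}\ll L^d,\qquad
\sum_{\substack{\rr\in\cR(X)\\ \Phi(\rr)\Delta(\rr)\ge Q}}
\frac{\Phi(\rr)}{C_1\cdots C_k}\ll\frac{L^d}{Q^{1/(8k)}}+L^{d-1}.
\]
\end{lemma}

\begin{proof}
Fix the signs of the $A_i$, and split the $n_{ij}$ into boxes
$N_{ij}\le n_{ij}<2N_{ij}$, where the $N_{ij}$ are powers of $2$. On a box,
$\Delta(\rr)$ has the order of
$\Delta:=\prod_i\max\{1,\prod_jN_{ij}/N_{ji}\}$. There are
$O((\log2\Delta)^{k-1}L^d)$ boxes with a given value of $\Delta$. If $c_i\ne0$
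then $\Phi(\rr)\le C_i$, so $1\ll\Phi(\rr)\le X$. For a power $Y$ of $2$, let
$P(Y)$ be the proportion of the tuples in the box that come from some
$\rr\in\cR(X)$ with $Y\le\Phi(\rr)<2Y$. These tuples contribute
$O(YP(Y)/\Delta)$ to our sums. Put $\theta=1/(2k)$. It is enough to prove that
\begin{equation}\label{eq:PY}
P(Y)\ll Y^{-1-\theta/2}\Delta^{3/4},
\end{equation}
apart from terms whose overall contribution is $O(L^{d-1})$.

Since $A_i$ and $B_i$ are coprime, we have
\begin{equation}\label{eq:coprime}
\gcd(c_i,A_i)\mid b_i,\qquad\gcd(c_i,B_i)\mid a_i.
\end{equation}
Multiplying the congruences $a_iA_i\equiv b_iB_i\pmod g$ shows that $g$ divides
$(\prod a_i-\prod b_i)\prod B_i$. If $V$ is not of Segre type, it follows that
$g\ll1$. In this case $\eta\gg1$ as well, because $(b_i/a_i)_i\notin G$. Thus
$Y\ll1$ and \eqref{eq:PY} is trivial.

Assume now that $V$ is of Segre type. We may fix the set
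$R=\{i\mid c_i\ne0\}$, which has $m\ge3$ elements. For $i\notin R$ we have
$C_i\ll1$, so the entries $n_{ij}$ with an index outside $R$ are bounded. Give
the edge $\{i,j\}$ of the complete graph on $R$ the weight
$W_{ij}=N_{ij}N_{ji}$, and put $Z=Y\Delta^{-1/2}$. Since $C_i\ge Y$ for
$i\in R$, we have
\begin{equation}\label{eq:degree}
\prod_{j\in R\setminus\{i\}}W_{ij}\gg|A_i|B_i\gg Z^2\qquad(i\in R).
\end{equation}
We may assume that $Z$ is large, since otherwise \eqref{eq:PY} is trivial.

Our tuples satisfy
\begin{equation}\label{eq:cond}
\gcd(A_i,B_i)=1,\qquad g\mid c_i,\qquad|c_i|\le gC_i/Y
\end{equation}
for all $i$, with some $g\ll Y$. Fix $g$ and a forest $F$ on $R$, and fix all
the $n_{ij}$ with $\{i,j\}\notin F$. We claim that \eqref{eq:cond} holds for a
proportion
\begin{equation}\label{eq:forest}
\ll\prod_{\{i,j\}\in F}\frac1{\min\{Z,W_{ij}\}}
\end{equation}
of the choices for the other entries. Let $i$ be a leaf of $F$, joined to $j$.
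The only unknowns in the $i$th condition are $n_{ij}$ and $n_{ji}$. They must
be coprime, and lie in a lattice of determinant at least $g/|a_ib_i|$ and in a
symmetric convex region of area $O(gW_{ij}/Y)$. As in \cite[Lemma~2]{hb}, this
leaves $O(1+W_{ij}/Y)$ pairs. Indeed, either the region contains two
independent lattice vectors, in which case the count is bounded by a multiple
of area over determinant, or it contains at most two coprime pairs from the
lattice. Fixing the pair, deleting the leaf and repeating, we obtain
\eqref{eq:forest}.

Suppose that $m=3$. Apply \eqref{eq:degree} at the vertex opposite the heaviest
edge. This shows that two edges have weight $\gg Z$. Taking them for $F$ and
summing over $g$, we get $P(Y)\ll YZ^{-2}=\Delta/Y$. There are $O(L^6)$ boxes
and $O(L)$ values of $Y$, so the overall contribution is $O(L^7)$. This is
acceptable, as $d\ge9$.

Let $m\ge4$, and suppose that there is a forest $F$, avoiding some vertex
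$i\in R$, such that
\begin{equation}\label{eq:heavy}
\prod_{e\in F}\min\{Z,W_e\}\gg Z^{1+\theta}.
\end{equation}
Choose first the entries in row and column $i$. They determine $c_i\ne0$, and
$g$ is a divisor of $c_i$ of size $O(Y)$. On average there are
$O(Y^{\theta/2})$ such divisors. If these entries are all at most $2Y$, this is
the divisor bound. Otherwise one of them runs over an interval of length at
least $Y$. With the rest fixed, coprimality and the condition $g\mid c_i$
confine it to $O(1)$ classes modulo $g$, so the average is $O(\log Y)$. Now
\eqref{eq:forest} gives $P(Y)\ll Y^{\theta/2}Z^{-1-\theta}$, which implies
\eqref{eq:PY}.

We look for such a forest. Suppose first that all the weights are at most $Z$.
By \eqref{eq:degree} their product is $\gg Z^m$. Delete a vertex at which the
left side of \eqref{eq:degree} is smallest. The remaining weights have product
$\gg Z^{m-2}$. So the star at one of the $m-1$ remaining vertices has product
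$\gg Z^{2(m-2)/(m-1)}\ge Z^{4/3}$, and satisfies \eqref{eq:heavy}.

Suppose next that $W_e>Z$ for some edge $e$. By \eqref{eq:degree}, a vertex
outside $e$ lies on an edge $e'$ with $W_{e'}\ge Z^\theta$. We can take
$F=\{e,e'\}$ unless these edges cover $R$. After relabelling, the only case
left is that in which $R=\{1,2,3,4\}$, $e=\{1,2\}$, and the four edges between
$\{1,2\}$ and $\{3,4\}$ have weight less than $Z^\theta$. Then $W_{34}\gg Z$ by
\eqref{eq:degree}. The integer
\[
E:=\frac{a_1a_2A_1A_2-b_1b_2B_1B_2}{n_{12}n_{21}}\ll Z^{4\theta}
\]
depends only on the entries with exactly one index in $\{1,2\}$. Let $N$ be the
largest of the corresponding $N_{ij}$. If $E\ne0$, then \eqref{eq:coprime} and
the relation $g\mid n_{12}n_{21}E$ give $g\ll Z^{4\theta}$. If $E=0$, the entry
of size $N$ is determined by the others. Using \eqref{eq:forest} with the edges
$\{1,2\}$ and $\{3,4\}$, we obtain
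\[
P(Y)\ll Z^{4\theta-2}+\frac Y{NZ^2}\ll Z^{-1-\theta}+\frac\Delta{NY}.
\]
The first term satisfies \eqref{eq:PY}. The sum of $1/N$ over the boxes in
question is $O(L^4)$, so the second contributes $O(L^5)$ overall. This
finishes the proof.
\end{proof}

\subsection{Estimating the error terms --- first step}\label{s:first}

We now bound the contribution to $\sum\cE_\rr(T)$ from lattice points that do
not give points of $U$. We start with the coordinate hyperplanes.

\begin{lemma}\label{lem:zero}
The number of pairs $(\rr,\vv)$ with $\rr\in\cR_0(X)$,
$\vv\in\Lambda_\rr\cap TK_\rr$ and $v_1\cdots v_k=0$ is
\[
\ll X^{k-1}\big(T^{k-1}L^d+L^{d-1}\big).
\]
\end{lemma}

\begin{proof}
Fix the signs of the $A_i$ and the non-empty set $I=\{l\mid v_l=0\}$, and let
$S$ be its complement. Cut $\cD$ into $O(L^d)$ cells by a grid of mesh $1/L$.
Take a cell that meets $\cD_0$, and fix a matrix $D\in\cD_0$ in it. If $D(\rr)$
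lies in the cell, then
\[
1\le n_{ij}\ll X^{D_{ij}},\qquad1\le|v_l|\ll TX^{D_{ll}}\quad(l\in S).
\]
Regard these integers as independent random variables, uniform in ranges of
this shape, and define $x_l,y_l$ by \eqref{eq:par} and \eqref{eq:n}. Put
$t=\sum_{l\in I}D_{ll}$, so that $t\ge\kappa$. There are $O(T^{\#S}X^{k-t})$
tuples in all. We need the probability that
\[
F:=\sum_{l\in S}a_lx_l\quad\text{and}\quad J:=\sum_{l\in S}b_ly_l
\]
are equal.

Choose $i,j\in I$ as in Lemma~\ref{lem:matrix}(2). For $l\in S$, the variable
$n_{lj}$ occurs in $F$ but not in $J$, while $n_{il}$ occurs in $J$ but not in
$F$. Let $F'$ and $J'$ be obtained by replacing these variables with
independent copies $n'_{lj}$ and $n'_{il}$. Given all the other variables, $F$
and $J$ are independent. Two applications of Cauchy's inequality yield
\[
\Pr(F=J)^2\le\Pr(F=F')\Pr(J=J').
\]

Put $\xi=\sum_{l\in I}(D_{ll}-D_{lj})$, a sum of non-negative terms. We have
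$\sum_{l\in S}D_{lj}=1-t+\xi$. So the probability that $n_{lj}=n'_{lj}$ for all
$l\in S$ is $O(X^{t-1-\xi})$. Suppose instead that $n_{lj}\ne n'_{lj}$ for some
$l\in S$, and fix the variables outside row $l$. The equation $F=F'$ then
prescribes the non-zero integer
\[
(n_{lj}-n'_{lj})v_l\prod_{h\ne l,j}n_{lh}.
\]
By the divisor bound this has probability $O(X^{\kappa/4}/(TX))$. Since $X$ is
large in terms of $T$, we deduce that
\[
\Pr(F=F')\ll X^{t-1}(X^{-\xi}+X^{-\kappa/2}).
\]
In the same way $\Pr(J=J')\ll X^{t-1}$. The cell therefore contributes
\[
\ll T^{\#S}X^{k-1}(X^{-\xi/2}+X^{-\kappa/4}).
\]

If $\#I=1$, summing over the cells gives $O(T^{k-1}X^{k-1}L^d)$. If $\#I\ge2$,
then $\xi\ge|D_{ll}-D_{lj}|$ for some $l\ne j$. The linear function
$D_{ll}-D_{lj}$ is not constant on $\cD$. So for each integer $n\ge0$ there are
$O(L^{d-1})$ cells with $n\le L|D_{ll}-D_{lj}|<n+1$. Hence the sum of
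$X^{-\xi/2}$ over the cells is $O(L^{d-1})$, as required.
\end{proof}

For $V$ of Segre type, the spaces $V_\pi$ contain about $X^k$ integer vectors
of size $X$. The next result shows that very few of these lie in our lattices.

\begin{lemma}\label{lem:diag}
There are $O(X^{k-1}L^{d-1})$ pairs $(\rr,\vv)$, with $\rr\in\cR_0(X)$,
$\vv\in\Lambda_\rr\cap K_\rr$ and $v_1\cdots v_k\ne0$, that give a point of
some $V_\pi$.
\end{lemma}

\begin{proof}
Such pairs exist only if $V$ is of Segre type. Fix $\pi$, let $R$ be the set of
indices that it moves, and let $m=\#R$. For $i\notin R$ we have $c_i=0$. Hence
$m\ge3$, by regularity. Moreover $C_i\ll1$ for $i\notin R$, so that $u\ll1/L$
when Lemma~\ref{lem:matrix}(3) is applied to $D=D(\rr)$. Put $n_{ii}=|v_i|$.
The pair $(\rr,\vv)$ is determined up to signs by the full matrix $(n_{ij})$.
There are $O(X^{k-m})$ choices for the entries outside $R\times R$, of which
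only the diagonal ones can be unbounded.

View a position $e=(i,j)\in R\times R$ with $j\ne\pi(i)$ as an arc from $i$ to
$\pi^{-1}(j)$. These arcs form the complete directed graph on $R$. Cancel
$n_{i,\pi(i)}$ from the equation $a_ix_i=b_{\pi(i)}y_{\pi(i)}$. We find that
the product of the $n_e$ over the arcs leaving $i$, divided by the product over
the arcs entering $i$, lies in a fixed finite set. At each prime, decompose the
valuations of the $n_e$ into directed cycles and paths. This gives
\begin{equation}\label{eq:cycles}
n_e=n_e^0\prod_{\mathcal{C}\ni e}t_{\mathcal{C}},
\end{equation}
where $(n_e^0)$ lies in a fixed finite set, $\mathcal{C}$ runs over the simple
directed cycles, and the $t_{\mathcal{C}}\le X$ are positive integers.

If $m\ge4$, give every arc the weight $\gamma_e=1/2$. If $m=3$, put
$\gamma_e=1/3$ at the three diagonal positions and $\gamma_e=2/3$ at the other
three. In both cases every cycle has total weight at least $1$, with equality
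for at most $\binom k2$ cycles. The entries of $D$ in $R\times R$ have sum
$m+O(1/L)$, and so Lemma~\ref{lem:matrix}(3) gives
\begin{equation}\label{eq:gamma}
\sum_e(1-\gamma_e)D_e\ge1-O(1/L).
\end{equation}

Fix the $n_e$, and let $N_e\ge n_e$ be the least power of $2$ that is at least
$X^{D_e}$. Once the $N_e$ are given, \eqref{eq:size} and the row sums of $D$
leave $O(X^m/\prod N_e)$ choices for the entries $n_{i,\pi(i)}$ with $i\in R$.
By \eqref{eq:gamma} this is $O(X^{m-1}\prod N_e^{-\gamma_e})$. Summing over the
$N_e$ gives $O(X^{m-1}\prod n_e^{-\gamma_e})$. Finally we sum over the
$t_{\mathcal{C}}$ in \eqref{eq:cycles}. Each cycle of weight $1$ contributes a
factor $O(L)$, and the others contribute $O(1)$. The total is
$O(X^{k-1}L^{k(k-1)/2})$, and $k(k-1)/2\le d-1$ for $k\ge4$.
\end{proof}

\subsection{Estimating the error terms --- second step}\label{s:second}

Write $N(X)$ for $N(X;\Omega)$ in the case $\cB=[-1,1]^{2k}$ and $q=1$. The
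lattice points that remain are counted by this function at a smaller height.

\begin{lemma}\label{lem:error}
We have $N(X)\ll X^{k-1}L^d$ and
\[
\sum_{\rr\in\cR_0(X)}\cE_\rr(T)\ll TX^{k-1}L^d.
\]
\end{lemma}

\begin{proof}
If $\vv\in\Lambda_\rr\cap TK_\rr$ gives a point of $U$, then the vector $\zz$
is counted by $N(TX)$, and it determines $(\rr,\vv)$. Once $L\ge T^{1-k}$,
Lemmas \ref{lem:zero} and \ref{lem:diag} therefore show that
\begin{equation}\label{eq:rec}
\sum_{\rr\in\cR_0(X)}\cE_\rr(T)\ll T^{2-k}N(TX)+TX^{k-1}L^d.
\end{equation}
Every $\zz$ counted by $N(X)$ has an optimal permutation. Apply
Lemma~\ref{lem:cover} to each of the $k!$ fibrations, followed by
\eqref{eq:vol}, \eqref{eq:fibre}, Lemma~\ref{lem:vol} and \eqref{eq:rec}. We
obtain
\[
N(X)\ll X^{k-1}L^d+T^{2-k}N(TX).
\]
Thus $f(X):=N(X)X^{1-k}(\log X)^{-d}$ satisfies
\[
f(X)\le C+CTf(TX)
\]
for all $X\ge X_0(T)$, where $C\ge1$ is independent of $T$. On taking
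$T=1/(2C)$ and iterating, we see that $f$ is bounded. This is the first
assertion. Inserting it into \eqref{eq:rec} gives the second, for every $T$.
\end{proof}

\subsection{Summing the main term}\label{s:sum}

Lemma~\ref{lem:vol} allows us to truncate $w(\rr)$, after which the sum over
$\rr$ is elementary.

\begin{lemma}\label{lem:sum}
The product $c(\Omega)$ converges. For any Jordan measurable $\cD'\subset\cD$,
we have
\[
\sum_{\substack{\rr\in\cR(X)\\ D(\rr)\in\cD'}}w(\rr)
=\big(\vol(\cD')c(\Omega)+o(1)\big)L^d.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:fp} we have $w(\rr)=w_\infty(\rr)\prod_pf_p(\rr)/\prod n_{ij}$.
Fix $Q>q$. Let $f_p^Q=\min\{f_p,Q\}$ for $p\le Q$, and $f_p^Q=1$ for $p>Q$. Let
$w_\infty^Q=\min\{w_\infty,Q\}$ if $\prod_i\max\{1,|r_i|\}\le Q$, and
$w_\infty^Q=0$ otherwise. Let $w^Q$ be obtained from $w$ by making these
replacements. Then $w^Q\le w$. Since $w_\infty\ll1/\eta$ and $f_p\le g_p$,
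equality holds unless $\Phi(\rr)\Delta(\rr)\gg Q$. By \eqref{eq:vol} and
Lemma~\ref{lem:vol}, replacing $w$ by $w^Q$ changes the sum by
\begin{equation}\label{eq:tail}
O(Q^{-1/(8k)}L^d+L^{d-1}).
\end{equation}

To sum $w^Q$, fix the signs and divide the $n_{ij}$ into boxes
$N_{ij}\le n_{ij}<(1+\lambda)N_{ij}$, for a small fixed $\lambda>0$. The boxes
with some $N_{ij}<L$ contribute $o(L^d)$ and may be discarded. This disposes of
the regularity condition, since $c_i=0$ forces $C_i\ll1$. In the other boxes
the $n_{ij}$ become uniformly distributed modulo any fixed integer. Moreover,
the proportion of tuples in which two entries share a prime greater than $P$
is $O_\lambda(1/P)$.

Consider the function equal to $\prod_pf_p^Q(\rr)$ when $(n_{ij})$ comes from
some $\rr$, and to $0$ otherwise. By these remarks, its mean over a box tends
uniformly to the product of its $p$-adic means. The matrix of valuations
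$e(\nu)$ has probability $(1-1/p)^{k(k-1)}p^{-|\nu|}$. Given this matrix, $\rr$
is uniformly distributed in a coset of $G(\ZZ_p)$, which has measure
$(1-1/p)^{k-1}$. The $p$-adic mean is therefore
\[
\tau_p^Q:=\Big(1-\frac1p\Big)^d\int_{G(\QQ_p)}p^{-|\nu|}f_p^Q(\rr)\dd^\times\rr.
\]
For $p>Q$ this is $1+O(p^{-2})$, by \eqref{eq:toric}.

The sum over the boxes is now a Riemann sum in the variables $\log n_{ij}$. We
make the unimodular change of variables to
\[
\log|r_i|,\quad\log|A_i|,\quad\log n_{ij}\qquad(i,j<k,\ i\ne j).
\]
On the support of $w_\infty^Q$ we have $\log|A_i|=L(1-D_{ii})+O_Q(1)$ and
$\log n_{ij}=LD_{ij}+O_Q(1)$. Letting $X\to\infty$ and then $\lambda\to0$, we
find that the sum of $w^Q$ is $(\vol(\cD')c^Q+o(1))L^d$, where
\[
c^Q:=\int_{G(\RR)}w_\infty^Q(\rr)\dd^\times\rr\cdot\prod_p\tau_p^Q.
\]
Taking $\cD'=\cD$ and using Lemma~\ref{lem:vol}, we see that $c^Q$ is bounded
independently of $Q$. Each factor of $c^Q$ is non-decreasing in $Q$. By
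\eqref{eq:fubini} and monotone convergence, $c(\Omega)$ converges and
$c^Q\to c(\Omega)$ as $Q\to\infty$. The lemma now follows from \eqref{eq:tail}.
\end{proof}

When $\cB=[-1,1]^{2k}$ and $q=1$ we have $w_\infty>0$ and $f_p\ge1$, so this
proof also shows that $c(\Omega)>0$.

\subsection{The final step}\label{s:final}

Combining Lemmas \ref{lem:cover}, \ref{lem:error} and \ref{lem:sum} with
\eqref{eq:fibre}, for each of the fibrations, we obtain
\[
N(X;\Omega)\le\big(k!\vol(\cD_0)c(\Omega)+O(T)+o(1)\big)X^{k-1}L^d.
\]
As $T$ is arbitrary, this is the upper bound in \eqref{eq:main}. For the lower
bound we must make sure that no point is counted twice.

\begin{lemma}\label{lem:lower}
Suppose that the closure of $\cB$ meets no coordinate hyperplane. Then the
identity is the only optimal permutation for at least
\[
\big(\vol(\cD_0)c(\Omega)+o(1)\big)X^{k-1}L^d
\]
of the vectors counted by $N(X;\Omega)$.
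\end{lemma}

\begin{proof}
Fix a small $\ep>0$. Let $\cD_\ep$ be the set of $D\in\cD$ whose entries are
all at least $\ep$, and for which
\[
\prod_iD_{ii}\ge\ep+\prod_iD_{i,\pi(i)}\qquad(\pi\ne\mathrm{id}).
\]
Then $\vol(\cD_\ep)\to\vol(\cD_0)$ as $\ep\to0$. Let $\cR_\ep$ be the set of
$\rr\in\cR(X)$ with $D(\rr)\in\cD_\ep$ and $\gcd(A_i,B_j)\le Ln_{ij}$ for all
$i\ne j$. If the last condition fails, then two entries of $(n_{ij})$ have a
common factor greater than $L^{1/k^2}$. This happens for a proportion $o(1)$ of
each dyadic box, uniformly. Among the $\rr$ with $\Phi(\rr)\Delta(\rr)<Q$, for
any fixed $Q$, such failures therefore contribute $o(L^d)$ to $\sum w(\rr)$.
Hence Lemmas \ref{lem:vol} and \ref{lem:sum} give
\begin{equation}\label{eq:good}
\sum_{\rr\in\cR_\ep}w(\rr)=\big(\vol(\cD_\ep)c(\Omega)+o(1)\big)L^d.
\end{equation}

Let $\rr\in\cR_\ep$. Then $C_i\ge X^\ep$, so no $c_i$ vanishes. It follows that
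any two of the $v_i$ are independent linear forms on $\Lambda_\rr$. The points
of $\Lambda_\rr\cap K_\rr$ that do not give points of $U$ thus lie in $O(1)$
proper subspaces. By Lemma~\ref{lem:lattice}(2) there are $O(\cE_\rr(T))$ of
them.

For $i\ne j$ we apply Lemma~\ref{lem:lattice}(3) to the forms $x_i=A_iv_i$ and
$y_j=B_jv_j$. The lattice contains the vector with
$(v_i,v_j)=(c_j,-c_i)/\gcd(c_i,c_j)$ and all other coordinates zero. Evaluating
the forms there and using \eqref{eq:coprime}, we find that
$h\le|a_jb_i|\gcd(A_i,B_j)\ll Ln_{ij}$. Therefore
\[
\gcd(x_i,y_j)\ll Ln_{ij}X^{\ep/(2k)}\qquad(i\ne j)
\]
for all but $O(\cE_\rr(T)+\vol(K_\rr)L^{-1}\log L)$ points of
$\Lambda_\rr\cap K_\rr$.

Consider one of the remaining points with $\zz\in X\cB$. Since $|x_i|\gg X$, we
have $\Gamma_{ij}\le D_{ij}+\ep/(2k)+o(1)$. By Lemma~\ref{lem:cover} we also
have $0\le D_{ij}\le\Gamma_{ij}\le1$. So for $\pi\ne\mathrm{id}$ and large $X$,
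\[
\prod_i\Gamma_{i,\pi(i)}\le\prod_iD_{i,\pi(i)}+\frac\ep2+o(1)
<\prod_iD_{ii}=\prod_i\Gamma_{ii}.
\]
Thus the identity is the only optimal permutation for $\zz$. We sum over
$\rr\in\cR_\ep$, using \eqref{eq:vol}, \eqref{eq:fibre}, \eqref{eq:good} and
Lemmas \ref{lem:vol} and \ref{lem:error}. This produces
\[
\big(\vol(\cD_\ep)c(\Omega)+O(T)+o(1)\big)X^{k-1}L^d
\]
distinct vectors of the required kind. The lemma follows on letting $T\to0$ and
then $\ep\to0$.
\end{proof}

The sets that Lemma~\ref{lem:lower} provides for the $k!$ fibrations are
disjoint. This gives the lower bound in \eqref{eq:main} for boxes that stay
away from the coordinate hyperplanes. These hyperplanes are null sets for
$\mu_\infty$, so an arbitrary box can be approximated from within by finitely
many disjoint boxes of this kind. Hence \eqref{eq:main} holds in general.

Finally, M\"obius inversion gives
\[
N_{U,H}(B)=\frac12\sum_{n=1}^\infty\mu(n)N\big(B^{1/(k-1)}/n\big).
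\]
By Lemma~\ref{lem:error} and dominated convergence we may insert
\eqref{eq:main} term by term. We conclude that
\[
N_{U,H}(B)\sim\frac{\vol(\cD)\,\omega_\infty}{2\zeta(k-1)}
\prod_p\Big(1-\frac1p\Big)^d\omega_p\cdot B\Big(\frac{\log B}{k-1}\Big)^d,
\]
which proves the theorem.

\begin{thebibliography}{99}

\bibitem{bt}
V.V. Batyrev and Yu. Tschinkel, Tamagawa numbers of polarized algebraic
varieties. \emph{Ast\'erisque} \textbf{251} (1998), 299--340.

\bibitem{bnr}
J. Benatar, A. Nishry and B. Rodgers, Moments of polynomials with random
multiplicative coefficients. \emph{Mathematika} \textbf{68} (2022), 191--216.

\bibitem{birch}
B.J. Birch, Forms in many variables. \emph{Proc. Roy. Soc. Ser. A}
\textbf{265} (1961/62), 245--263.

\bibitem{bbs}
V. Blomer, J. Br\"udern and P. Salberger, On a certain senary cubic form.
\emph{Proc. London Math. Soc.} \textbf{108} (2014), 911--964.

\bibitem{segre}
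R. de la Bret\`eche, R\'epartition des points rationnels sur la cubique de
Segre. \emph{Proc. London Math. Soc.} \textbf{95} (2007), 69--155.

\bibitem{bd}
T.D. Browning and U. Derenthal, Manin's conjecture for a quartic del Pezzo
surface with $\mathbf{A}_4$ singularity. \emph{Ann. Inst. Fourier} \textbf{59}
(2009), 1231--1265.

\bibitem{bmw}
T.D. Browning, R. Munshi and V.Y. Wang, Beyond the square-root barrier: cubic
forms of Perazzo type. \texttt{arXiv:2604.19045} (2026).

\bibitem{cassels}
J.W.S. Cassels, \emph{An introduction to the geometry of numbers}.
Springer-Verlag, 1959.

\bibitem{cr}
C.S. Chan and D.P. Robbins, On the volume of the polytope of doubly stochastic
matrices. \emph{Experiment. Math.} \textbf{8} (1999), 291--300.

\bibitem{davenport}
H. Davenport, On a principle of Lipschitz. \emph{J. London Math. Soc.}
\textbf{26} (1951), 179--183.

\bibitem{des}
K. Destagnol, La conjecture de Manin pour une famille de vari\'et\'es en
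dimension sup\'erieure. \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{166}
(2019), 433--486.

\bibitem{ekedahl}
T. Ekedahl, An infinite version of the Chinese remainder theorem.
\emph{Comment. Math. Univ. St. Paul.} \textbf{40} (1991), 53--59.

\bibitem{fmt}
J. Franke, Yu.I. Manin and Yu. Tschinkel, Rational points of bounded height on
Fano varieties. \emph{Invent. Math.} \textbf{95} (1989), 421--435.

\bibitem{hnr}
A.J. Harper, A. Nikeghbali and M. Radziwi\l\l, A note on Helson's conjecture on
moments of random multiplicative functions. \emph{Analytic number theory},
145--169, Springer, 2015.

\bibitem{hl}
W. Heap and S. Lindqvist, Moments of random multiplicative functions and
truncated characteristic polynomials. \emph{Q. J. Math.} \textbf{67} (2016),
683--714.

\bibitem{hb}
D.R. Heath-Brown, Diophantine approximation with square-free numbers.
\emph{Math. Z.} \textbf{187} (1984), 335--344.

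\bibitem{mm}
M. Marcus and H. Minc, Some results on doubly stochastic matrices.
\emph{Proc. Amer. Math. Soc.} \textbf{13} (1962), 571--579.

\bibitem{peyre}
E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano.
\emph{Duke Math. J.} \textbf{79} (1995), 101--218.

\bibitem{vw}
R.C. Vaughan and T.D. Wooley, On a certain nonary cubic form and related
equations. \emph{Duke Math. J.} \textbf{80} (1995), 669--735.

\end{thebibliography}

\end{document}
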